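\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oe}{O_\eps}
\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\need}{\mathsf{need}}
\newcommand{\exc}{\mathsf{exc}}
\newcommand{\tn}[1]{\|#1\|_{(\mu)}}

\title{Deterministic Dynamic Matching\\ in Constant Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider approximate maximum matching in a graph whose edges are inserted and deleted over time. For every fixed $\eps>0$, we give a deterministic algorithm that explicitly maintains a $(2+\eps)$-approximate maximum weight matching in a general graph with constant worst-case update time. Even for unweighted graphs, the best published deterministic bounds were $O(\log^7 n)$ worst-case and $O(\log n)$ amortized. The published constant-time algorithms use both randomization and amortization.

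The algorithm has two main parts:
\begin{itemize}
\item A fractional matching that handles any $b$ consecutive updates in $O(b+\mu)$ time, where $\mu$ is the matching number.
\item A deterministic rounding procedure with constant worst-case overhead. It rests on a linear-time method for splitting a graph into many parts with nearly equal degrees.
\end{itemize}
\end{abstract}

\section{Introduction}

In the maximum weight matching problem, the input is an $n$-vertex graph with positive edge weights, and we seek a heaviest set of vertex-disjoint edges. A matching is $c$-approximate if it has at least a $1/c$ fraction of the optimal weight. Offline, a $(1+\eps)$-approximation takes linear time~\cite{DP14}. In the \emph{fully dynamic} problem, each update inserts or deletes an edge, and we must keep an approximate matching while spending little time per update.

The fastest algorithms for this problem achieve ratio $2$ or $2+\eps$, and they make two concessions. The first is \emph{randomization}: if the adversary cannot predict the matching, few deletions hit it. The second is \emph{amortization}: an expensive repair is charged to the many updates that made it necessary. With both concessions, constant update time has been known since the work of Solomon~\cite{Sol16}. A long line of work has removed one or both of them at the price of logarithmic factors~\cite{BHN16,ACC18,CS18,BFH19,Waj20,BK21,Kis22,BKSW24}. This leaves the question of whether constant update time is possible with neither. We show that it is.

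\subsection{Our Results}

We use a word RAM with $\Theta(\log n)$-bit words. The graph is simple and initially empty.

\begin{theorem}[Constant Update Time]\label{thm:main}
Fix $\eps>0$. There is a deterministic algorithm that, after $n\log^{O(1)}n$ preprocessing time, explicitly maintains a $(2+\eps)$-approximate maximum weight matching in a fully dynamic general graph with integer weights in $[1,n^{O(1)}]$. Every update takes $O(1)$ time in the worst case.
\end{theorem}

The closest earlier results are for unweighted graphs. Kiss~\cite{Kis22} gave a deterministic $(2+\eps)$-approximation with worst-case update time $O(\log^7 n)$. Bhattacharya, Kiss, Sidford and Wajc~\cite{BKSW24} obtained amortized time $O(\log n)$ deterministically, and $O((\log\log n)^2)$ with high probability against an adaptive adversary. To our knowledge, no published deterministic algorithm has sublogarithmic update time for any constant ratio, even with amortization.

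We have not optimized the dependence on $\eps$. Our treatment of weights makes it exponential in $1/\eps$. The algorithm also relies on table lookups, so the word RAM matters.

\subsection{Our Techniques}

Consider an unweighted graph with matching number $\mu$. An approximate matching stays good for $\eps\mu$ updates, during which a new one can be prepared in the background~\cite{GP13}. So it suffices to process \emph{every} batch of $\eps\mu$ updates, and then output a matching, in $O(\mu)$ time. As in~\cite{ACC18,Waj20,BK21}, we round a fractional matching to a subgraph with $O(\mu)$ edges and run a static algorithm on it.

\textbf{A Fractional Matching with Small Potential.}
We place edges on geometric levels as in~\cite{BHI15}, and charge upward and downward moves at different rates as in~\cite{GKKP17}. In those algorithms a vertex saves up potential and then moves many edges at once. Ours moves one edge at a time. Each vertex slightly overestimates the edges for which it is not responsible, and this makes every move release a fixed amount of potential. Between updates the total potential is only $O(\mu)$, so the amortized bound holds within each batch.

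\textbf{Splitting in Linear Time.}
Following~\cite{Waj20,BKSW24}, we partition the edges of a level into many samples, so that a damaged sample can be replaced. Producing $k$ samples by repeated halving costs $\log k$ per edge. To avoid this, we first group the edges into low-degree \emph{pieces} whose degree vectors have only $O(m/\log n)$ nonzero entries in total. The halving then runs on these vectors and never reads the edges.

\textbf{Coordinating the Levels.}
Samples from different levels could all overload the same vertices. We therefore sample levels separately only while their errors can simply be added. Two such stages bring the maximum degree down to $O((\log\log n)^2)$. At this point pairwise independent sampling has so few seeds that one machine word can track the error of all of them.

\subsection{Related Work}

Polylogarithmic update times for approximate matching begin with~\cite{OR10,BGS11}, and deterministic ones with~\cite{BHN16}. For \emph{fractional} matching and vertex cover, deterministic constant amortized time was achieved with a constant ratio in~\cite{BCH17,GKKP17}, and with ratio $2+\eps$ in~\cite{BK19}. The published worst-case bounds for these problems are logarithmic or larger~\cite{BHN17,SUZ24}. For \emph{maximal} matching, Chuzhoy, Khanna and Song~\cite{CKS26} recently obtained deterministic amortized time $n^{1/2+o(1)}$.

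For weighted general graphs, Bernstein, Dudeja and Langley~\cite{BDL21} gave a randomized $(2+\eps)$-approximation with polylogarithmic worst-case update time. We handle weights along their lines, using the unfolding of Kao et al.~\cite{KLST01} and the weight classes of Gupta and Peng~\cite{GP13}.

\subsection{Notation}

It suffices to prove ratio $2+O(\eps)$ when $\eps$ is below a small absolute constant and $R:=1/\eps$ is a power of two. Let $\delta:=\eps^4$ and $\lambda:=\lceil\log_2 n\rceil$. We assume that $n$ is large in terms of $\eps$, since otherwise brute force works. From now on $O(\cdot)$ hides absolute constants, $\Oe(\cdot)$ hides functions of $\eps$, and $o(\cdot)$ refers to $n\to\infty$ with $\eps$ fixed.

A function of $o(\lambda)$ bits can be evaluated in constant time from a precomputed table of size $n^{o(1)}$. A table of size $O(n)$ finds the first and last set bit of a word. Memory is polynomial in size and need not be initialized. A deletion comes with a pointer to its edge, and a reinserted edge counts as a new edge.

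For a multigraph $F$, let $|F|$ be its number of edges and $d_F$ its degree vector. If its edges carry values $y_e$, the \emph{load} of $v$ is $y(v):=\sum_{e\ni v}y_e$, and $|y|:=\sum_e y_e$. Inside a norm, $y$ denotes the vector of loads. A fractional matching $x$ has all loads at most $1$. It satisfies $|x|\le 2\mu$, since the endpoints of a maximum matching cover all edges.

We measure errors in the norm $\tn{z}$, the sum of the $\mu$ largest values $|z(v)|$. It satisfies
\begin{equation}\label{eq:norm}
\tn{z}\le\min\{\|z\|_1,\ \sqrt{\mu}\,\|z\|_2\}.
\end{equation}
Graphs are unweighted until Section~\ref{sec:weighted}.

\section{A Fractional Matching with Small Potential}\label{sec:frac}

Let $\alpha_i:=\delta(1+\eps)^{-i}$ be the \emph{value} of level $i\ge0$.

\begin{theorem}[Fractional Matching]\label{thm:frac}
We can deterministically maintain levels $0\le\ell(e)\le\Oe(\lambda)$ such that, after each update, $x_e:=\alpha_{\ell(e)}$ is a fractional matching, and every edge of positive level has an endpoint of load at least $1-\eps$. Any $b$ consecutive updates take $\Oe(b+\mu)$ time, where $\mu$ is the matching number just before them.
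\end{theorem}

\subsection{The Algorithm}

Each endpoint of an edge may or may not \emph{hold} it. We use the following notions.

\begin{itemize}
\item \emph{Extreme Levels.} Let $\lo(v)$ be the smallest level of an edge at $v$. Let $\hi(v)$ be the largest level of an edge held by $v$, or $0$ if $v$ holds nothing.
\item \emph{Apparent Load.} An edge $e$ at $v$ has \emph{apparent value} $x_e$ if $v$ holds it, and $(1+\eps/2)x_e$ otherwise. Let $P(v)$ be the sum of these values.
\item \emph{Need.} If $\hi(v)=0$, let $\need(v):=0$. Otherwise let
\[
\need(v):=\frac{\max\{0,\,1-\delta-P(v)\}}{\eps\,\alpha_{\hi(v)}}.
\]
\item \emph{Stable States.} A vertex is \emph{overloaded} if $x(v)>1$ and \emph{needy} if $\need(v)\ge1$. The state is \emph{stable} if it has no such vertices.
\end{itemize}

We maintain two invariants.
\begin{itemize}
\item[(I1)] Every edge of positive level is held by some endpoint.
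\item[(I2)] Every edge $e$ at $v$ has $\ell(e)\ge\hi(v)-1$. If $v$ does not hold $e$, then $\ell(e)\ge\hi(v)$.
\end{itemize}
After each update, we make Up and Down moves in any order until the state is stable.

\begin{leftbar}
\noindent\textbf{Insertion of $e$.} Each endpoint $v$ proposes level $\lo(v)$ if $\hi(v)\ge1$ or $x(v)>1-\delta$, and level $0$ otherwise. The edge takes the larger proposal, and is held by the endpoints that proposed this level.

\smallskip\noindent\textbf{Deletion of $e$.} Remove $e$.

\smallskip\noindent\textbf{Up move at an overloaded $v$.} Let $i=\lo(v)$. Vertex $v$ takes hold of all its edges of level $i$. One of them, $e=uv$, moves to level $i+1$ and is then held by $v$ alone.

\smallskip\noindent\textbf{Down move at a needy $v$.} Let $i=\hi(v)$, and take an edge $e=uv$ of level $i$ held by $v$. If $u$ also holds $e$, then $v$ releases it. Otherwise $e$ moves to level $i-1$, $v$ keeps holding it, and $u$ takes hold of it exactly when $\hi(u)=i$.
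\end{leftbar}

An overloaded vertex has an edge of value above $1/n$. So all values stay above $1/(2n)$, and there are $\Oe(\lambda)$ levels. Each of the four operations takes $\Oe(1)$ time with the data structures of Appendix~\ref{app:ds}.

\begin{claim}
Every operation preserves (I1) and (I2).
\end{claim}
\begin{proof}
Invariant (I1) is immediate. For (I2), note that lowering $\hi(v)$ only weakens the condition. This handles deletions and releases.

Consider an insertion at $v$. If $\hi(v)\ge1$, then $v$ proposes $\hi(v)-1$ or $\hi(v)$. The edge is either held at that level or placed strictly higher, and $\hi(v)$ is unchanged. If $\hi(v)=0$, then $\hi(v)$ stays $0$ or becomes $\lo(v)$, and (I2) holds either way.

Before an Up move, (I2) gives $\hi(u),\hi(v)\le i+1$. So $u$ need not hold $e$ at its new level. Afterwards $\hi(v)=i+1$, all edges at $v$ have level at least $i$, and $v$ holds those of level $i$.

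When a Down move lowers $e$, vertex $u$ did not hold it, so $\hi(u)\le i$. Invariant (I2) requires $u$ to hold $e$ at level $i-1$ only if $\hi(u)=i$, and in that case it does.
\end{proof}

\subsection{Bounding the Update Time}

Let $\exc(v)$ be the least number of single-level increases that would remove the overload at $v$. That is, $\exc(v)$ is the minimum of $\sum_{e\ni v}s_e$ over nonnegative integers $s_e$ with $\sum_{e\ni v}x_e(1+\eps)^{-s_e}\le1$. It appears only in the analysis. Define
\[
\Phi:=\sum_v\big(\need(v)+(1-\eps/6)\,\exc(v)\big).
\]

\begin{lemma}[Moves]\label{lem:moves}
Every move decreases $\Phi$ by at least $\eps/6$.
\end{lemma}
\begin{proof}
Only the terms of $u$ and $v$ change.

\emph{Up move.} The edge $e$ has the largest value at $v$. Some minimizer in the definition of $\exc(v)$ has $s_e\ge1$: if $s_e=0$, moving one unit to $s_e$ from another edge does not increase the resulting load. Hence $\exc(v)$ drops by $1$. Also $\exc(u)$ does not increase. Afterwards $P(v)\ge x(v)>1-\delta$, so $\need(v)=0$.

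It remains to bound $\need(u)$. The level $\hi(u)$ does not increase. If $u$ held $e$, then $P(u)$ drops by $\alpha_i-(1+\eps/2)\alpha_{i+1}=\eps\alpha_{i+1}/2$. Since $\hi(u)\le i+1$, the need rises by at most $1/2$. If $u$ did not hold $e$, then $P(u)$ drops by $(1+\eps/2)\eps\alpha_{i+1}$. In this case $\hi(u)\le i$, so the need rises by at most
\[
\frac{1+\eps/2}{1+\eps}\le1-\frac{\eps}{3}.
\]
In both cases $\Phi$ drops by at least $(1-\eps/6)-(1-\eps/3)=\eps/6$.

\emph{Down move.} The level $\hi(v)$ does not increase. A release raises $P(v)$ by $\eps\alpha_i/2$, so it lowers $\need(v)$ by at least $1/2$ and changes no other term. Lowering $e$ raises $P(v)$ by $\eps\alpha_i$, so $\need(v)$ drops by at least $1$. Afterwards $x(v)\le P(v)\le1-\delta$, so $\exc(v)=0$. At $u$, the apparent load rises and $\hi(u)$ is unchanged, so $\need(u)$ does not increase. Finally, $\exc(u)$ rises by at most $1$, since one increase undoes the move.
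\end{proof}

\begin{lemma}[Updates]\label{lem:updates}
An insertion or deletion in a stable state raises $\Phi$ by $O(R)$.
\end{lemma}
\begin{proof}
Let $v$ be an endpoint of the updated edge $e$. A deletion does not raise $\exc(v)$. By (I2), the apparent value of $e$ at $v$ was at most $(1+\eps)\alpha_{\hi(v)}$, so $\need(v)$ rises by at most $R+1$.

An insertion raises $P(v)$, and it changes $\hi(v)$ only when $x(v)>1-\delta$. So it does not raise $\need(v)$. If $x(v)\le1-\delta$ beforehand, then $\exc(v)$ stays $0$. Otherwise $v$ has an old edge of value at least $x_e$. Raising this edge and $e$ by $R$ levels each at least halves both, which removes load at least $x_e$. Hence $\exc(v)\le2R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Since $\Phi\ge0$, Lemma~\ref{lem:moves} shows that we always reach a stable state. There $x$ is a fractional matching. A vertex with $\hi(v)\ge1$ has $P(v)\ge1-2\delta$, and so $x(v)\ge(1-2\delta)/(1+\eps/2)\ge1-\eps$. With (I1), this gives the claim about edges of positive level.

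There are at most $2|x|/(1-\eps)\le8\mu$ such vertices. In a stable state each contributes less than $1$ to $\Phi$, and the other vertices contribute nothing. So $\Phi\le8\mu$. By Lemmas~\ref{lem:moves} and~\ref{lem:updates}, the next $b$ updates cause $O(R\mu+R^2b)$ moves.
\end{proof}

\section{Splitting a Graph in Linear Time}\label{sec:split}

Let $k$ be a power of two. A \emph{$k$-split of quality $h$} of a multigraph $F$ is a partition of its edges into classes $F_1,\dots,F_k$, possibly empty, such that
\[
\sum_{c=1}^k\|d_{F_c}-d_F/k\|_2^2\le h|F|.
\]

We use the standard greedy rule for max-cut. A \emph{$k'$-way greedy step} partitions a family of vectors into $k'$ parts. It takes the vectors one at a time and adds each to the part whose current sum has the least inner product with it.

\begin{claim}\label{cl:greedy}
Let $a_1,\dots,a_r$ be vectors with sum $s$. Apply greedy steps recursively, where the numbers of ways at the successive depths have product $k$. Then the sums $s_1,\dots,s_k$ of the final parts satisfy $\sum_c\|s_c-s/k\|_2^2\le\sum_j\|a_j\|_2^2$.
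\end{claim}
\begin{proof}
Let $X$ be the sum of $\langle a_i,a_j\rangle$ over pairs $i<j$ in the same part. Initially $2X\le\|s\|_2^2$. A minimum is at most an average, so after a round of $k'$-way steps, $X$ is at most $1/k'$ times its previous value. At the end,
\[
\sum_c\|s_c\|_2^2=\sum_j\|a_j\|_2^2+2X\le\sum_j\|a_j\|_2^2+\|s\|_2^2/k.
\]
Now use $\sum_c\|s_c-s/k\|_2^2=\sum_c\|s_c\|_2^2-\|s\|_2^2/k$.
\end{proof}

\begin{lemma}[Small Degrees]\label{lem:small}
If $k$ and the maximum degree of $F$ are at most $\lambda^7$, a $k$-split of quality $2$ can be found in $O(|F|+k)$ time.
\end{lemma}
\begin{proof}
Apply Claim~\ref{cl:greedy} to the incidence vectors of the edges, writing $k$ as a product of $O(1)$ powers of two, each at most $\sqrt\lambda$. During a step, the degrees of a vertex in the new parts occupy $O(\sqrt\lambda\log\lambda)=o(\lambda)$ bits. So one table lookup finds the best part for an edge.
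\end{proof}

\begin{lemma}[Large Degrees]\label{lem:large}
If $k=O(n)$ and $F$ has maximum degree at most $2k\lambda^6$, a $k$-split of quality $12\lambda^4$ can be found in $O(|F|+k)$ time.
\end{lemma}
\begin{proof}
Let $m=|F|$ and $\Lambda=\lambda^4$. If $m\le k\Lambda$, put at most $\Lambda$ edges in each class. Then $\sum_c\|d_{F_c}\|_2^2\le2m\Lambda$, which suffices. So assume $m>k\Lambda$.

\emph{Groups.} Orient the edges arbitrarily. Each vertex of out-degree at least $k\Lambda$ forms its own \emph{tail group}. Pack the remaining tails into groups, closing a group as soon as its total out-degree reaches $k\Lambda$. A packed group thus has degree below $2k\Lambda$. Form \emph{head groups} in the same way from in-degrees. Each side has at most $2m/(k\Lambda)$ groups, each of degree at most $2k\lambda^6$. Number the head groups $0,1,2,\dots$.

\emph{Pieces.} Each head group cuts its edges into \emph{bundles} of $\Lambda$ edges, the last possibly shorter, and numbers them. The \emph{index} of an edge is the number of its bundle. There are at most $2k\lambda^2$ indices, so each side has at most $4m/\lambda^2$ pairs (group, index).

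For each tail group and index $j$, sort the corresponding edges by head group. Cut this list into \emph{runs} of $\Lambda$ edges, the last possibly shorter. Label a run by $(j,I)$, where $I$ is the smallest dyadic interval containing the numbers of its head groups. A \emph{piece} is the union of all runs with one label. Represent each piece by its vector of degrees at the tail groups and head groups.

Every entry of this vector is at most $\Lambda$. A head group meets the piece only in its $j$th bundle. If $|I|=1$, the whole piece lies in one bundle. If $|I|>1$, every run of the piece has heads in both halves of $I$, and a sorted list contains at most one such run. So each tail group contributes at most $\Lambda$ edges. The entries of all vectors sum to $2m$, and hence their squares sum to at most $2m\Lambda$.

There are also few nonzero entries. The number at tail groups is at most the number of runs, which is at most $m/\Lambda+4m/\lambda^2$. A head group lies in at most $\lambda+1$ of the dyadic intervals, so each bundle meets at most $\lambda+1$ pieces. The total is therefore $O(m/\lambda)$.

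\emph{The split.} Radix sorting constructs the pieces and their sparse vectors in $O(m)$ time. Here $I$ is determined by the highest bit in which the first and last head numbers of the run differ. Partition the pieces by $\log_2k=O(\lambda)$ rounds of $2$-way greedy steps. A round costs time proportional to the number of nonzero entries, so all rounds take $O(m+k)$ time. Each edge receives the class of its piece.

\emph{Quality.} Write $d(g)$ and $d_c(g)$ for the degrees of a group $g$ in $F$ and $F_c$, and put $V(g)=\sum_c(d_c(g)-d(g)/k)^2$. Claim~\ref{cl:greedy} gives $\sum_gV(g)\le2m\Lambda$. A vertex that forms its own tail group has out-degree error exactly $V(g)$. For a packed tail group, writing $d^+$ for out-degrees,
\[
\sum_{v\in g}\sum_c\big(d^+_c(v)-d^+(v)/k\big)^2\le\sum_cd_c(g)^2=V(g)+d(g)^2/k\le V(g)+2\Lambda\,d(g).
\]
The same holds for heads. So the squared errors of all out-degrees and in-degrees total at most $6m\Lambda$. A degree is the sum of an out-degree and an in-degree, which costs another factor of $2$.
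\end{proof}

\section{Dynamic Rounding}\label{sec:round}

We now turn the fractional matching into a sparse subgraph.

\begin{theorem}[Sparsifier]\label{thm:sparse}
There is a deterministic data structure that processes any $b$ consecutive updates in $\Oe(b+\mu)$ time, with $\mu$ as in Theorem~\ref{thm:frac}. On a query, it returns in $\Oe(\mu+1)$ time a multiset $K$ of $\Oe(\mu)$ current edges, each of multiplicity at most $R^2$. Moreover, there are a fractional matching $x$ and a set $B$ of $O(\eps\mu)$ vertices such that:
\begin{itemize}
\item[(a)] $\tn{\delta d_K-x}=O(\eps\mu)$, and
\item[(b)] every edge outside $K$ has an endpoint $v$ with $v\in B$ or $x(v)\ge1-\eps$.
\end{itemize}
\end{theorem}

An \emph{item} is a copy of an edge together with a level value. We view $x$ as a collection of items and pass it through five stages. Each stage spends $\Oe(1)$ worst-case time per item inserted into or deleted from its input. We assume $\mu\ge1$ in the error bounds, since an empty graph has no items.

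\subsection{Thinning One Level}

\begin{lemma}[One Level]\label{lem:level}
Let $F$ be an initially empty dynamic multigraph. Suppose that, at all times, each subgraph $F'$ of $F$ has a $k$-split of quality $h$ that can be found in $O(|F'|+k)$ time. Then in $\Oe(1)$ worst-case time per update we can maintain a multiset $S$ of edges of $F$, with multiplicities at most $R$, such that the following holds. With $N:=|F|+kR^2$, we have $|S|=O(RN/k)$ and
\[
\tfrac kR\,d_S-d_F=z'+z'',\qquad\text{where}\quad\|z'\|_1=O(\eps N),\quad\|z''\|_2^2=O(hkN).
\]
\end{lemma}
\begin{proof}
Divide the updates of $F$ into \emph{epochs}. An epoch that starts with $N=N_0$ consists of $kR$ \emph{rounds} of $\lfloor N_0/(kR^2)\rfloor\ge1$ updates each. Its length is between $\eps N_0/2$ and $\eps N_0$. So $N$ changes by a factor $1\pm O(\eps)$ over any three consecutive epochs.

\emph{Preparing classes.} During an epoch we run the following job in the background. We traverse the edges that were present at its start, and copy those not yet deleted into a graph $F'$. We compute a $k$-split of $F'$, and call a class \emph{good} if
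\[
|F'_c|\le4|F'|/k\qquad\text{and}\qquad\|k\,d_{F'_c}-d_{F'}\|_2^2\le4hk|F'|.
\]
By Markov's inequality at least $k/2$ classes are good. Given $d_{F'}$ and its norm, we can test a class in $O(1+|F'_c|)$ time by expanding the square. The job thus takes $O(N_0)$ time, or $O(R)$ per update.

A good class is \emph{usable} while at most $8\eps N_0/k$ of its edges have been deleted. This epoch and the next contain at most $3\eps N_0$ deletions. They spoil fewer than $3k/8$ classes, so a usable class exists throughout the next epoch. We keep a deletion counter for each class and a linked list of the usable ones.

\emph{The output.} The multiset $S$ is the union of $R$ \emph{slots}. At the start of each round, we pick a usable class prepared in the previous epoch. During the round we empty the least recently filled slot, and refill it with the surviving edges of this class. This takes $O(N/k)$ time, or $O(R^2)$ per update. An edge deleted from $F$ leaves all slots at once. To start the process, we imagine two earlier epochs in which $F$ stayed empty.

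\emph{The error.} Every slot has $O(N/k)$ edges, which gives the bound on $|S|$. The vector $\frac kRd_S-d_F$ is the average of $k\,d_A-d_F$ over the slots $A$. For the one slot being replaced, this vector has $\ell_1$ norm $O(N)$, so it contributes $O(\eps N)$ to the average.

Any other slot $A$ came from a class $F'_c$ that was usable at most $R$ rounds ago. These rounds contain $O(\eps N/k)$ updates, so $|F'_c\setminus A|=O(\eps N/k)$. Also $F'$ was taken in one of the last three epochs, so it differs from $F$ in $O(\eps N)$ edges. Now write
\[
k\,d_A-d_F=(k\,d_{F'_c}-d_{F'})+(d_{F'}-d_F)-k\,d_{F'_c\setminus A}.
\]
The first term has squared $\ell_2$ norm $O(hkN)$, and the others have $\ell_1$ norm $O(\eps N)$. Averaging preserves both bounds.
\end{proof}

\subsection{Thinning and Trimming All Levels}

The next two stages take a threshold $\omega<\delta$. The first raises the smallest value of an item, and the second enforces a degree bound.

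\begin{leftbar}
\noindent\textbf{Thin$(\omega)$.} Items of value at least $\omega$ pass unchanged. For each level of value $\alpha<\omega$, let $k$ be the largest power of two with $k\alpha\le\omega$. Apply Lemma~\ref{lem:level} to the items of this level. Output $S$, giving each of its items the largest level value that is at most $k\alpha/R$.

\smallskip\noindent\textbf{Trim$(\omega)$.} Each vertex numbers its items $1,2,\dots$, and we call these numbers \emph{ports}. A new item takes the next port. When an item leaves, the item with the last port takes its place. Output the items whose two ports are both at most $D:=\lceil8/(\eps\omega)\rceil$.
\end{leftbar}

Trim is the marking rule of Solomon's bounded-degree sparsifier~\cite{Sol18}. It reports a change of port as a deletion and an insertion, and it reports deletions first. Its output therefore always has maximum degree at most $D$. Every output item of Thin has value at least $\eps\omega/4\ge2/D$.

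\begin{lemma}[Thin]\label{lem:thin}
Suppose that the input $y$ of Thin$(\omega)$ uses a fixed range of $J$ levels, and that those of value below $\omega$ satisfy the hypothesis of Lemma~\ref{lem:level} with quality $h\ge1$. If $hJ\omega=o(1)$ and $|y|=O(\mu)$, then the output $y'$ satisfies $|y'|=O(\mu)$ and $\tn{y'-y}=O(\eps\mu)$.
\end{lemma}
\begin{proof}
Let $N_i$ be the quantity $N$ for a thinned level $i$. Since $k\alpha_i\le\omega$,
\[
Y:=\sum_i\alpha_iN_i\le|y|+J\omega R^2=O(\mu).
\]
Level $i$ outputs total value $O(\alpha_iN_i)$, so $|y'|=O(\mu)$. The vectors $\alpha_iz'$ from Lemma~\ref{lem:level}, together with the rounding to level values, contribute $\ell_1$ error $O(\eps Y)$. The vectors $\alpha_iz''$ contribute $\ell_2$ error at most
\[
\sum_iO\big(\sqrt{h\omega\,\alpha_iN_i}\big)=O\big(\sqrt{hJ\omega Y}\big)=o(\sqrt\mu),
\]
by Cauchy--Schwarz. Apply~\eqref{eq:norm} to each part.
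\end{proof}

\begin{lemma}[Trim]\label{lem:trim}
Let $x$ be a fractional matching. Suppose that the input $y$ of Trim$(\omega)$ has all values at least $2/D$, and that $\eta:=\tn{y-x}\le\mu$. Then at most $\eta$ vertices have more than $D$ items, and the output $y'$ satisfies $\tn{y'-x}\le3\eta$.
\end{lemma}
\begin{proof}
Let $B$ be the set of vertices with more than $D$ items. Each has $y(v)>2$, and so $y(v)-x(v)>1$. As $\eta\le\mu$, this forces $|B|<\mu$. Hence $|B|\le\sum_{v\in B}(y(v)-x(v))\le\eta$. The items beyond port $D$ at $v\in B$ have total value at most $y(v)-2\le y(v)-x(v)$. So Trim drops total value at most $\eta$, and $\|y'-y\|_1\le2\eta$.
\end{proof}

\subsection{Selecting a Sample}

\begin{lemma}[Select]\label{lem:select}
Let $y$ be the output of Trim$(\omega)$ with $\omega=(\log_2\lambda)^{-2}$. With $O(1)$ worst-case time per change to $y$, we can support the following query whenever $|y|=O(\mu)$. In $\Oe(\mu)$ time, return a set $K$ of $O(\mu/\delta)$ items that contains all items of value $\delta$ and satisfies $\tn{\delta d_K-y}=O(\eps\mu)$.
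\end{lemma}
\begin{proof}
Here $D=\Oe(\log^2\lambda)$, so every fixed power of $D$ is at most $\lambda^{1/8}$.

\emph{Seeds.} The \emph{label} of an item is its pair of ports, ordered by the names of its endpoints. At most two items at a vertex share a label, because the port at this vertex is one of the two entries. Take a prime $Q\in[D^2,2D^2]$ and identify labels with distinct residues modulo $Q$. A \emph{seed} is a pair $s=(s_1,s_2)$ of residues. It samples an item $e$ with label $a$ if
\[
(s_1a+s_2)\bmod Q<\lfloor Qy_e/\delta\rfloor.
\]
Let $K_s$ be the sample. It contains every item of value $\delta$.

Under a uniform seed, $e$ is sampled with probability $\pi_e=\lfloor Qy_e/\delta\rfloor/Q$, and items with different labels are pairwise independent. So $d_{K_s}(v)$ has mean $\pi(v)$ and variance at most $2\pi(v)$. Define
\[
\mathsf{cost}(s):=\sum_v\Big(\big(d_{K_s}(v)-\pi(v)\big)^2+d_{K_s}(v)\Big).
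\]
Its average is at most $3\sum_v\pi(v)\le6|y|/\delta$. We return $K=K_s$ for a seed of least cost. Then $|K|\le3|y|/\delta$ and $\|\delta d_K-\delta\pi\|_2^2\le6\delta|y|$. Also $|\delta\pi_e-y_e|\le1/Q\le y_e/(2D)$, so $\|\delta\pi-y\|_1\le|y|/D=o(\mu)$. The error bound follows from~\eqref{eq:norm}.

\emph{Finding the best seed.} The \emph{type} of an item is its label and level. There are $D^{O(1)}$ types. The \emph{state} of a vertex lists the types at its $D$ ports, and has $o(\lambda)$ bits. The contribution of a vertex to $Q^2\mathsf{cost}(s)$ is a nonnegative integer of size $D^{O(1)}$ that depends only on its state and on $s$.

We store the residues modulo $\lambda$ of all $Q^2$ integers $Q^2\mathsf{cost}(s)$ in a single word of $o(\lambda)$ bits. When a vertex changes state, one table lookup updates this word. We also store an old exact value of each integer, and refresh one of these, in cyclic order, after each change to $y$. Between two refreshes an integer moves by at most $Q^2D^{O(1)}<\lambda/2$. So its old value and its current residue determine its current value.

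If there are at most $\sqrt\lambda$ items, all the integers are below $\lambda$. They then equal their residues, and one lookup finds the best seed. Otherwise $\mu=\Omega(|y|)=\Omega(\sqrt\lambda/D)$, which exceeds $Q^2$, and we can afford to examine every seed.

\emph{Listing the sample.} We keep a list of the items of each type, and a word that marks the nonempty types. Given this word and $s$, a lookup yields the next nonempty type sampled by $s$. So listing takes $O(1+|K|)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $\omega_1=\lambda^{-6}$ and $\omega_2=(\log_2\lambda)^{-2}$. Maintain $x$ by Theorem~\ref{thm:frac} and feed it to the pipeline
\[
\text{Thin}(\omega_1)\to\text{Trim}(\omega_1)\to\text{Thin}(\omega_2)\to\text{Trim}(\omega_2)\to\text{Select}.
\]
We report the changes to $x$ each time it becomes stable, with all deletions of items before all insertions. The input of the first stage is then always a fractional matching.

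In the first Thin stage, a level of value $\alpha$ has maximum degree at most $1/\alpha\le2k\lambda^6$, and $k=O(n)$. So Lemma~\ref{lem:large} applies. Here $h=12\lambda^4$ and $J=\Oe(\lambda)$, so $hJ\omega_1=o(1)$.

In the second Thin stage, both $k$ and the maximum degree are $\Oe(\lambda^6)\le\lambda^7$. So Lemma~\ref{lem:small} applies. All input values are at least $\eps\omega_1/4$, so $J=\Oe(\log\lambda)$. With $h=2$ we get $hJ\omega_2=o(1)$.

Thus a change to $x$ costs $\Oe(1)$ time in the whole pipeline, which gives the time bound. At a query, $|x|\le2\mu$. Applying Lemmas~\ref{lem:thin}--\ref{lem:select} in turn, each stage outputs total value $O(\mu)$ and is within $O(\eps\mu)\le\mu$ of $x$ in the norm $\tn{\cdot}$. This proves (a). Each Thin stage makes at most $R$ copies of an item, so multiplicities are at most $R^2$.

Let $B$ consist of the vertices that exceed the port limit in either Trim stage. By Lemma~\ref{lem:trim}, $|B|=O(\eps\mu)$. An edge of level $0$ with no endpoint in $B$ passes every stage and belongs to $K$. An edge of positive level has an endpoint of load at least $1-\eps$. This proves (b).
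\end{proof}

\section{Maintaining a Weighted Matching}\label{sec:weighted}

Let $G$ be the input graph, with weights $w$, and let $\Opt=\Opt(G)$ be its maximum matching weight. Until Section~\ref{sec:general}, the weights are positive even integers bounded by some $W=\Oe(1)$.

The \emph{unfolded graph} $\Gamma$~\cite{KLST01,BDL21} has vertices $v^1,\dots,v^W$ for each vertex $v$. An edge $uv$ of weight $w$ gives the $w$ unweighted edges $u^iv^{w+1-i}$ for $1\le i\le w$, which we call its \emph{strands}. For nonnegative integers $p_v$, let $C(p):=\{v^i:i\le p_v\}$. The $i$th strand of $uv$ avoids $C(p)$ exactly when $p_u<i\le w-p_v$. Hence
\begin{equation}\label{eq:strands}
\text{exactly }\max\{0,\,w(uv)-p_u-p_v\}\text{ strands of $uv$ have no endpoint in }C(p).
\end{equation}

Let $\mu$ be the matching number of $\Gamma$, and let $M^*$ be an optimal matching of $G$. The strands of $M^*$ form a matching, so $\mu\ge\Opt$. Conversely, let $p_v$ be the weight of the $M^*$-edge at $v$, or $0$ if there is none. Optimality gives $p_u+p_v\ge w(uv)$ for every edge. So $C(p)$ is a vertex cover of $\Gamma$, and $\mu\le2\Opt$.

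\subsection{Approximation Ratio}

We run Theorem~\ref{thm:sparse} on $\Gamma$. The next lemma is a version of the kernel argument of~\cite{BDL21} that tolerates our errors.

\begin{lemma}[Sparsifier $\Rightarrow$ Approximation]\label{lem:approx}
Let $H$ consist of the edges of $G$ that have a strand in $K$. Then $\Opt(H)\ge(1/2-O(\eps))\Opt$.
\end{lemma}
\begin{proof}
We use the theorem of Cunningham and Marsh~\cite{CM78}. For a graph $H$ with integer weights, it gives nonnegative integers $p_v$ for vertices and $z_U$ for odd vertex sets $U$ with $|U|\ge3$, such that the sets with $z_U>0$ form a laminar family, and
\[
p_u+p_v+\sum_{U\ni u,v}z_U\ge w(uv)\quad(uv\in H),\qquad\sum_vp_v+\sum_Uz_U\frac{|U|-1}{2}=\Opt(H).
\]
Applying it to the halved weights and doubling, we may take all these numbers to be even.

For each $U$ with $|U|>R$, add $z_U/2$ to $p_v$ for all $v\in U$, and set $z_U=0$. The inequalities remain true, and the objective grows by a factor of at most $1+\eps$. With $C=C(p)$ and $Z=\sum_Uz_U(|U|-1)/2$, we get
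\[
|C|+Z\le(1+\eps)\Opt(H)\le2\mu.
\]

Call an edge \emph{internal} if both endpoints lie in one set with $z_U>0$. By laminarity, each vertex of $G$ has fewer than $R$ internal edges. So at most $R^3$ members of $K$ at any vertex of $\Gamma$ are strands of internal edges. By~\eqref{eq:strands}, all other members of $K$ have an endpoint in $C$.

We now count the $\Opt$ disjoint strands of $M^*$. At most $|C|+|B|$ of them touch $C\cup B$. Among the rest, those of an edge $uv\in H$ number at most $\sum_{U\ni u,v}z_U$, by~\eqref{eq:strands}. Since $M^*$ is a matching, these total at most $Z$. Each remaining strand lies outside $K$. By Theorem~\ref{thm:sparse}(b), it has an endpoint of load at least $1-\eps$. Let $T$ contain one such endpoint per strand. Then $T\cap C=\emptyset$, $|T|\le\mu$, and
\[
\Opt\le|C|+|B|+Z+|T|.
\]

Every member of $K$ at $T$ is a strand of an internal edge or leads to $C$. Using Theorem~\ref{thm:sparse}(a) on both $T$ and $C$, and $\delta R^3=\eps$, we obtain
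\[
(1-\eps)|T|-O(\eps\mu)\le\delta\sum_{v\in T}d_K(v)\le\delta\sum_{v\in C}d_K(v)+\eps|T|\le|C|+O(\eps\mu).
\]
Hence $\Opt\le2|C|+Z+O(\eps\mu)\le2\Opt(H)+O(\eps)\Opt$.
\end{proof}

\subsection{Combining Two Dynamic Matchings}

The following lemma lets us pass between matchings while keeping a single explicit output. Devices with the same purpose appear in~\cite{SS21,BCD25}.

\begin{lemma}[Combining]\label{lem:combine}
Given two dynamic matchings $M_1,M_2$ with arbitrary positive weights, we can explicitly maintain a matching in their union of weight at least $(1-2\eps^2)\max\{w(M_1),w(M_2)\}$. The worst-case time is $\Oe(1)$ per change to $M_1$ or $M_2$.
\end{lemma}
\begin{proof}
The multigraph formed by $M_1$ and $M_2$ has maximum degree $2$. Keep a maximal family of edge-disjoint paths of $R^2$ edges in it, and discard a lightest edge of each path. This discards weight at most $\eps^2(w(M_1)+w(M_2))$. By maximality, each remaining component has $O(R^2)$ edges. Output an optimal matching of each component.

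A change destroys at most one path of the family. Any path that can then be added contains the new edge or an edge just freed. So all repairs take place within distance $O(R^2)$ of the change.
\end{proof}

\subsection{An $O(1)$-Update-Time Algorithm for Bounded Weights}

\begin{lemma}\label{lem:bounded}
For even weights bounded by $W=\Oe(1)$, we can explicitly maintain a matching of weight at least $(1/2-O(\eps))\Opt$ in $\Oe(1)$ worst-case time per update.
\end{lemma}
\begin{proof}
We keep two buffers, each containing a matching, and output their combination under Lemma~\ref{lem:combine}. A deleted edge leaves both buffers at once. All updates also enter a queue.

Time is divided into phases. If the \emph{current} buffer contains $M$ when a phase starts, the phase lasts $b=1+\lfloor\eps w(M)/W\rfloor$ updates. When its first update arrives, we start the following job, which we spread evenly over the $b$ updates.

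\begin{leftbar}
\noindent Apply the queued updates, up to and including the first of this phase, to the data structure for $\Gamma$. Query it and form $H$. Compute a matching of weight at least $(1-\eps)\Opt(H)$ in $\Oe(|H|)$ time by the deterministic algorithm of Duan and Pettie~\cite{DP14}. Empty the other buffer and write this matching into it, omitting edges deleted in the meantime. That buffer becomes current when the phase ends.
\end{leftbar}

Let $\Opt_0$ be the optimum at the start of the phase. If $b=1$, the job ends before any further update, and Lemma~\ref{lem:approx} applies directly. If $b\ge2$, then $bW\le2\eps w(M)\le2\eps\Opt_0$. An update changes the optimum by at most $W$, and removes weight at most $W$ from any matching. In both cases, the new current buffer has weight at least $(1/2-O(\eps))\Opt$ at the end of the phase, with a constant that does not depend on earlier phases. It loses only another $O(\eps)\Opt$ until it is replaced. This proves the ratio.

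In particular, $\Opt_0\le3w(M)=\Oe(b)$. The previous phase either had one update or changed the optimum by a factor $1\pm2\eps$. So its length, and the matching number of $\Gamma$ during it, are $\Oe(\Opt_0+1)$. By Theorem~\ref{thm:sparse}, the job takes $\Oe(\Opt_0+1)=\Oe(b)$ time.
\end{proof}

\subsection{General Weights}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the weight classes of~\cite{GP13}. The \emph{scale} of an edge is $\lfloor\log_Rw(e)\rfloor$. For each shift $s\in\{0,\dots,R-1\}$, ignore the edges whose scale is congruent to $s$ modulo $R$. For some $s$, this removes at most an $\eps$ fraction of the weight of $M^*$.

Fix $s$. The remaining scales form $O(\lambda)$ \emph{bands} of at most $R-1$ consecutive scales. In a band with lowest scale $\sigma$, replace each weight $w$ by $2\lfloor w/R^{\sigma-1}\rfloor$. This is an even integer of size at most $W:=2R^R$. Up to a common factor, it is within a factor $1-\eps$ of $w$. Run Lemma~\ref{lem:bounded} on each band. An update affects at most one band for each shift.

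From the union of the matchings of the bands, keep an edge if no matched edge of a higher band shares an endpoint with it. The kept edges form a matching $M_s$. An edge $f$ of the union meets at most two matched edges of the $j$th band below its own, and each has weight at most $\eps^jw(f)$. So the dropped edges carry at most a $2\sum_{j\ge1}\eps^j\le4\eps$ fraction of the weight of the union. For the best shift, $w(M_s)\ge(1/2-O(\eps))\Opt$.

To maintain $M_s$, each vertex stores its matched edge in each band, and a bit mask of the bands in which it is matched. A change in one band then costs $O(1)$ time. Finally, combine $M_0,\dots,M_{R-1}$ by $R-1$ successive applications of Lemma~\ref{lem:combine}. This multiplies the time by $\Oe(1)$, and retains a fraction $(1-2\eps^2)^{R}\ge1-2\eps$ of the largest weight.
\end{proof}

\appendix

\section{Fractional Matching: Details of Data Structures}\label{app:ds}

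The values $\alpha_i$ are rationals with a common denominator of $\Oe(\lambda)$ bits. So loads can be stored and compared exactly in $\Oe(1)$ time.

For each vertex $v$ and level $i$, we keep two doubly linked lists together with their lengths. One contains the edges of level $i$ that $v$ holds, and the other contains those it does not hold. Two bit masks record which of these lists are nonempty, and they give $\lo(v)$ and $\hi(v)$ in $\Oe(1)$ time. We also store $x(v)$, $P(v)$, and a global list of the overloaded and needy vertices.

The only step that involves many edges is taking hold of a whole level in an Up move. We do this by splicing one list onto the other, and we update $P(v)$ from the stored length. We must still be able to test in constant time whether $v$ holds a given edge. For this, all entries of an unheld list point to a shared flag. A splice sets this flag to ``held'' and gives the emptied list a fresh flag. An entry placed directly in a held list points to a flag that is permanently set. Unused flags are reclaimed by reference counting.

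Every other step moves $O(1)$ list entries and changes the status of at most two vertices.

\end{document}
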